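\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}
\begin{document}

\begin{center}
{\Large\bf An elementary proof of the birational superrigidity
of Fano hypersurfaces}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We give an elementary proof that every smooth hypersurface of degree
$M\geq 4$ in $\PP^M$ is birationally superrigid. We differentiate the
equations of the cones over the self-intersection of a mobile linear system
and apply B\'ezout's theorem. The argument is the same for all $M$. It needs
no vanishing theorem, connectedness principle, inversion of adjunction,
multiplier ideal or resolution of singularities.
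\end{quote}

\tableofcontents

\section{Introduction}

\subsection{The main result}

The ground field is $\CC$. Let $M\geq 4$, and let $V=\{F=0\}$ be any smooth
hypersurface of degree $M$ in $\PP=\PP^M$. The hyperplane class $H$ generates
$\operatorname{Pic}V$ (Lefschetz), and $K_V=-H$.

{\bf Theorem.} {\it No mobile linear system on $V$ has a maximal singularity.
Consequently, $V$ is birationally superrigid.}

The terms are recalled below. The usual consequences are these; see [P2] and
[C1].

{\bf Corollary.} {\it {\rm (i)} $V$ has no non-trivial rational fibration
with uniruled fibres.

{\rm (ii)} Every birational map from $V$ to a Mori fibre space is an
isomorphism.

{\rm (iii)} $\operatorname{Bir}V=\operatorname{Aut}V$, and $V$ is not
rational.}

Pukhlikov [P3] stated the theorem for $M\geq 6$, and de Fernex [dF] gave the
first complete proof. The contribution of this paper is a simpler proof.
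Apart from the theorems of Lefschetz, Bertini and Weierstrass, it relies only
on basic intersection theory [F].

\subsection{Superrigid varieties}

A linear system is {\it mobile} if it has no fixed components. For a mobile
system $\Sigma$ on a variety $X$ that is smooth in codimension one, take
$D\in\Sigma$ and put
$$
c(\Sigma,X)=\sup\{\,j/i \mid i,j\in{\mathbb Z}_{>0},\
|iD+jK_X|\neq\emptyset\,\},
$$
with $\sup\emptyset=0$. Following [P3], we call $V$ {\it birationally
superrigid} if
\begin{equation}\label{rigid}
c(\Sigma,V)\leq c(\Sigma',V')
\end{equation}
whenever $V\dashrightarrow V'$ is a birational map, $V'$ is smooth in
codimension one, $\Sigma'$ is a mobile system on $V'$, and $\Sigma$ is its
strict transform on $V$.

\subsection{Maximal singularities}

A {\it divisorial valuation} is a valuation $\nu=\ord_E$ of $\CC(V)$, where
$E$ is a prime divisor on a normal variety $V^\sharp$ with a birational
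morphism to $V$. The closure of the image of $E$ in $V$ is the {\it centre}
of $\nu$. The order of the Jacobian of $V^\sharp\to V$ along $E$ is the
{\it discrepancy} $a(\nu)\geq0$. We write
$\nu(\Sigma)=\min_{D\in\Sigma}\nu(D)$.

{\bf Definition 1.} A {\it maximal singularity} of a mobile system
$\Sigma\subset|nH|$ is a divisorial valuation $\nu$ with
$\nu(\Sigma)>n\,a(\nu)$.

{\bf Proposition 1 (Noether--Fano).} {\it If $\Sigma$ has no maximal
singularity, then {\rm(\ref{rigid})} holds.}

{\bf Proof.} Write $\Sigma=\{D+\ddiv f\}$ and $\Sigma'=\{D'+\ddiv f\}$, where
in both cases $f$ runs over the non-zero elements of the same
finite-dimensional space $U\subset\CC(V)$. Let $D\sim nH$, so that
$c(\Sigma,V)=n$. Choose a rational $n$-canonical form $\omega$ whose divisor
on $V$ is $-D$. Let $E\subset V'$ be a prime divisor and $\nu=\ord_E$. Then
$\ord_E\omega=n\,a(\nu)-\nu(D)$. Since $\Sigma'$ is mobile,
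$$
\ord_ED'=-\min_{f\in U}\nu(f)=\nu(D)-\nu(\Sigma).
$$
The sum of these two orders is $n\,a(\nu)-\nu(\Sigma)\geq0$. Hence
$|D'+nK_{V'}|\neq\emptyset$. Q.E.D.

\subsection{Order functions}

Given positive integers $\rho_1,\dots,\rho_M$, let $\deg_\rho f$ be the
largest value of $\sum\rho_i\alpha_i$ over the monomials $x^\alpha$ that
occur in a polynomial $f\in\CC[x]=\CC[x_1,\dots,x_M]$.

{\bf Definition 2.} An {\it order function with weights}
$\rho_1,\dots,\rho_M$ is a map
$w\colon\CC[x]\to{\mathbb Z}_{\geq0}\cup\{\infty\}$ such that

(a) $w(0)=\infty$, $w(f+g)\geq\min(w(f),w(g))$ and $w(fg)\geq w(f)+w(g)$;

(b) $w(x_i)\geq\rho_1$ for every $i$;

(c) $w(f)\leq\deg_\rho f$ for every $f\neq0$.

Polynomials with few common zeros cannot all have high order.

{\bf Proposition 2.} {\it Let $w$ be an order function with weights
$\rho_1,\dots,\rho_M$. Let $\Lambda$ be a vector space of polynomials of
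ordinary degree at most $\delta$, whose common zero set in ${\mathbb A}^M$
has dimension at most one. Then some $f\in\Lambda$ satisfies}
$$
w(f)\leq\frac{\delta}{M-1}\,(\rho_2+\dots+\rho_M).
$$

This follows from B\'ezout's theorem; see Section 2.1.

\subsection{Scheme of the proof}

Suppose that a mobile system $\Sigma\subset|nH|$ has a maximal singularity
$\nu$, with centre $B$. We need two known facts, which are proved in
Sections 1.1 and 2.2 respectively.

{\bf Proposition 3.} {\it Let $W$ be an effective cycle of codimension
$k\geq1$ on $V$, rationally equivalent to $eH^k$. Then the set
$\{z\in V\mid\mult_zW>e\}$ has dimension less than $k$.}

{\bf Proposition 4.} {\it Every $D\in\Sigma$ satisfies $\mult_BD>n$.}

Taking $k=1$, we see that $B$ is a point $o$. Choose homogeneous coordinates
$(x_0:\dots:x_M)$ in which $o$ is the origin of the chart
${\mathbb A}^M=\{x_0=1\}$, and let $H_\infty=\{x_0=0\}$. Choose
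$D_1,D_2\in\Sigma$ without common components, and let
$$
Z=D_1\cdot D_2\sim n^2H^2
$$
be their intersection cycle. It has dimension $M-3$ and degree $Mn^2$.

A general line $L\subset H_\infty$ misses $\Supp Z$. The projection
$\pi_L\colon\PP\dashrightarrow\PP^{M-2}$ from such a line is finite on
$\Supp Z$, and $(\pi_L)_*Z$ is an effective divisor of degree $Mn^2$. Let
$R_L$ be its equation, regarded as a form in $x_0,\dots,x_M$. Thus $R_L$
defines the cone over $Z$ with vertex $L$.

Let $\mathcal L$ be a dense open set of such lines. Take all partial
derivatives of order $n^2$, with respect to $x_0,\dots,x_M$, of all the forms
$R_L$ with $L\in\mathcal L$. Set $x_0=1$, and let $\Lambda\subset\CC[x]$ be
the span of the resulting polynomials. Their degrees are at most $(M-1)n^2$.

{\bf Proposition 5.} {\it {\rm (i)} For every choice of $\mathcal L$, the
common zero set of $\Lambda$ has dimension at most one.

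{\rm (ii)} For a suitable $\mathcal L$ there is an order function $w$, with
weights $\rho_1,\dots,\rho_M$, such that
$$
w(f)>n^2(\rho_2+\dots+\rho_M)\quad\text{for all }f\in\Lambda.
$$}

Part (i) is proved in Section 1.2 and part (ii) in Section 3.

{\bf Proof of the theorem.} Proposition 5 contradicts Proposition 2 with
$\delta=(M-1)n^2$. So maximal singularities do not exist, and Proposition 1
gives superrigidity. Q.E.D.

\subsection{Historical remarks}

Iskovskikh and Manin [IM] settled the case $M=4$. Pukhlikov treated $M=5$ in
[P1] and general hypersurfaces in [P2], and Cheltsov [Ch] treated further
small values of $M$. In [P3] Pukhlikov projected $Z$ from one general line
and applied the connectedness principle to the image. His argument has a gap:
a single projection need not preserve multiplicities in any neighbourhood of
a singular point. De Fernex, Ein and Musta\c t\u a pointed this out
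[dFEM1, Remark 4.2] and made the method work for $M\leq12$. De Fernex
completed the proof for all $M$ in the erratum to [dF].

The simplest earlier proof known to us is that of Zhuang [Z], as presented by
Koll\'ar [K]. It also starts from Propositions 1, 3 and 4. It then uses
inversion of adjunction, Corti's inequality [C2], multiplier ideals and Nadel
vanishing. It ends with a colength bound, which in [Z] rests on the
semicontinuity of log canonical thresholds and Howald's formula. The resulting
numerical contradiction requires $M\geq6$. Here Propositions 2 and 5 replace
all of these steps. We return to Pukhlikov's projections but use all of them
at once, so each has to preserve the multiplicity at only one point.

Several ingredients are borrowed. Propositions 1 and 4 are classical.
Proposition 3 is essentially [P3, Proposition 5] and goes back to Fano and
Segre. We prove it by Pukhlikov's method of residual intersections, moving the
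cycle as in Chow's moving lemma. Lemma 5 is a variant of the projection
estimates [P3, Corollary 6] and [dFEM1, Theorem 1.1], with a more direct
proof. The family of all cones over a cycle is familiar from the theory of
Chow forms. Differentiation followed by B\'ezout's theorem is the pattern of
Faltings's product theorem [Fa]. The count of monomials in Section 2.1 is
modelled on [dFEM2] and [Z]. Measuring differential forms in a logarithmic
basis is standard; see for instance [T]. What appears to be new is the use of
the space $\Lambda$ in this problem, together with the order function of
Section 3.2.

\section{Projections and multiplicities}

In this section we prove Proposition 3 and Proposition 5 (i). We use the
following standard properties of the multiplicity of an effective cycle of
pure dimension; for background see [F, \S\S4.3, 12.4].

(M1) The function $z\mapsto\mult_zW$ is upper semicontinuous. In projective
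space, $\mult_zW$ is the intersection number at $z$ of $W$ with a general
linear space of complementary dimension through $z$.

(M2) If $W_1$ and $W_2$ meet properly on a smooth variety, then
$\mult_z(W_1\cdot W_2)\geq\mult_zW_1\cdot\mult_zW_2$.

(M3) If $q$ is a finite morphism, then $\mult_{q(z)}q_*W\geq\mult_zW$.

\subsection{Cycles on a smooth hypersurface}

For a non-zero vector $p\in\CC^{M+1}$, let $Q_p\subset V$ be the polar divisor
$\sum p_i\,\partial F/\partial x_i=0$. Since $V$ is smooth, these divisors
form a base point free subsystem of $|(M-1)H|$.

{\bf Lemma 1.} {\it Let $W\sim eH^k$ be an effective cycle on $V$, and let
$S\subset V$ be a subvariety of dimension $k$. For general $p$ there is an
effective cycle $W'$ on $V$ such that

{\rm (i)} $W'\sim(M-1)eH^k$;

{\rm (ii)} $\mult_zW'\geq\mult_zW$ for every $z\in Q_p$;

{\rm (iii)} all but finitely many points of $S\cap\Supp W'$ lie in
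$Q_p\cap\Supp W$.}

{\bf Proof.} We may assume that $F(p)\neq0$. In $\PP^{M+1}$, with coordinates
$(z:t)$, $z\in\CC^{M+1}$, let $\widehat V$ and $\widehat W$ be the cones over
$V$ and $W$ with vertex $(0:1)$. The linear projection $q(z:t)=z+tp$ has
centre $(-p:1)\notin\widehat V$, so it gives a finite morphism
$q\colon\widehat V\to\PP$. The form
$$
\Phi(z,t)=\frac{F(z+tp)-F(z)}{t}
$$
does not vanish at the vertex, so its divisor meets $\widehat W$ properly. Put
$$
W'=q_*(\widehat W\cdot\ddiv\Phi).
$$

(i) On $\widehat V$ we have $q^*F=t\Phi$. The projection formula gives
$(q_*\widehat W)\cdot V=W+W'$. The cycle $q_*\widehat W$ has codimension $k$
and degree $Me$ in $\PP$, so $W+W'\sim MeH^k$ on $V$.

(ii) The equation of $Q_p$ is $\Phi(z,0)=0$. So for $z\in Q_p$ the divisor of
$\Phi$ passes through $(z:0)$, where $\widehat W$ has multiplicity
$\mult_zW$. Apply (M2) and (M3).

(iii) A point of $S\cap\Supp W'$ has the form $z'=z+tp$, with $z\in\Supp W$
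and $\Phi(z,t)=0$. If $t=0$, then $z'\in Q_p\cap\Supp W$. If $t\neq0$, then
$z$ and $z'$ are distinct points of $\PP$, and $p$ lies on the line joining
them. The triples consisting of a point of $\Supp W$, a different point of
$S$, and a point of the line joining them form a set of dimension at most
$(M-1-k)+k+1=M$. A general point of $\PP$ is therefore the last entry of only
finitely many triples. Q.E.D.

{\bf Proof of Proposition 3.} The set in question is closed. Suppose that it
contains a subvariety $S$ of dimension $k$. Apply Lemma 1 successively $k$
times, with general vectors $p^1,\dots,p^k$. We obtain an effective cycle
$W_k\sim(M-1)^keH^k$. By Bertini's theorem the set
$$
\Gamma=S\cap Q_{p^1}\cap\dots\cap Q_{p^k}
$$
consists of $(M-1)^k\deg S$ distinct points. By (ii), $W_k$ has multiplicity
greater than $e$ at each of them. By (iii), $S\cap\Supp W_k$ is finite. Now
(M2) gives
$$
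e\,(M-1)^k\deg S=(W_k\cdot S)\geq\sum_{z\in\Gamma}\mult_zW_k
>e\,(M-1)^k\deg S,
$$
which is absurd. Q.E.D.

\subsection{The zeros of $\Lambda$}

{\bf Proof of Proposition 5 (i).} By Proposition 3 with $k=2$, we have
$\mult_zZ\leq n^2$ outside a set of dimension at most one. Fix a point
$z\in{\mathbb A}^M$ with $\mult_zZ\leq n^2$; it need not lie on $Z$. We show
that $z$ is not a common zero of $\Lambda$.

A general $3$-plane $P\ni z$ meets $\Supp Z$ in a finite set, and
$(P\cdot Z)_z=\mult_zZ$. A general $2$-plane $\Pi$ with $z\in\Pi\subset P$
contains no point of this set other than $z$. The line $L=\Pi\cap H_\infty$ is
general, so $L\in\mathcal L$. The image $\pi_L(P)$ is a line through
$y=\pi_L(z)$, and no point of $\Supp Z$ other than $z$ lies over $y$. By the
projection formula,
$$
\mult_zR_L\leq\bigl(\pi_L(P)\cdot(\pi_L)_*Z\bigr)_y=(P\cdot Z)_z\leq n^2.
$$
If all derivatives of order $n^2$ of the form $R_L$ vanished at $z$, then by
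Euler's formula so would all derivatives of lower order. This would give
$\mult_zR_L>n^2$. Q.E.D.

\section{Orders of polynomials and of forms}

In this section we prove Propositions 2 and 4.

\subsection{A consequence of B\'ezout's theorem}

We use B\'ezout's theorem in this form [F, \S12.3]: if
$h_1,\dots,h_M\in\CC[x]$ have finitely many common zeros in ${\mathbb A}^M$,
then $\dim\CC[x]/(h_1,\dots,h_M)\leq\prod\deg h_i$.

{\bf Proof of Proposition 2.} Let $\lambda$ be the minimum of $w$ on
$\Lambda$. We may assume that $\lambda>0$. General elements
$f_2,\dots,f_M\in\Lambda$ have a common zero set of dimension at most one, and
a general linear form $f_1$ cuts it down to a finite set. Put
$$
I=(f_1^{\lambda},f_2^{\rho_1},\dots,f_M^{\rho_1}).
$$
The module $I^j/I^{j+1}$ is generated over $\CC[x]/I$ by the monomials of
degree $j$ in these $M$ generators. Summing over $j<k$ and using B\'ezout's
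theorem, we get
$$
\dim\CC[x]/I^k\leq\binom{k+M-1}{M}\,\lambda\,(\rho_1\delta)^{M-1}.
$$
By (a) and (b) of Definition 2, $w\geq k\rho_1\lambda$ on $I^k$. So by (c) the
monomials with $\deg_\rho<k\rho_1\lambda$ are linearly independent modulo
$I^k$. Their number is at least the volume of the corresponding simplex, whence
$$
\dim\CC[x]/I^k\geq\frac{(k\rho_1\lambda)^M}{M!\,\rho_1\cdots\rho_M}.
$$
Letting $k\to\infty$, we obtain
$\lambda^{M-1}\leq\delta^{M-1}\rho_2\cdots\rho_M$. The inequality between the
geometric and arithmetic means finishes the proof. Q.E.D.

\subsection{Logarithmic forms}

Let $\nu=\ord_E$. Fix algebraic local coordinates $t,y_2,\dots,y_{M-1}$ on
$V^\sharp$ at a general point of $E$, with $E=\{t=0\}$. Expand a rational
differential form $\omega$ in exterior products of
$$
dt/t,\ dy_2,\ \dots,\ dy_{M-1},
$$
and let $\nu(\omega)$ be the least value of $\nu$ on its coefficients.

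{\bf Lemma 2.} {\it Let $f\in\CC(V)$, and let $\omega,\eta$ be rational forms.

{\rm (i)} $\nu(f\omega)=\nu(f)+\nu(\omega)$ and
$\nu(\omega\wedge\eta)\geq\nu(\omega)+\nu(\eta)$.

{\rm (ii)} $\nu(df)\geq\nu(f)$, with equality if $\nu(f)\neq0$.

{\rm (iii)} If $\omega$ generates the canonical sheaf of $V$ at a point of the
centre of $\nu$, then $\nu(\omega)=a(\nu)+1$.}

{\bf Proof.} Part (i) is clear. For (ii), write $f=t^ku$ with $\nu(u)=0$. Then
$df=f\,(k\,dt/t+du/u)$. The coefficients of $du/u$ are regular along $E$, and
its coefficient at $dt/t$ vanishes on $E$. Part (iii) is the definition of the
discrepancy, since $dt=t\cdot dt/t$. Q.E.D.

We apply the lemma to the identity
\begin{equation}\label{wedge}
\frac{\partial f}{\partial z_i}\,dz_1\wedge\dots\wedge dz_j
=\pm\,df\wedge dz_1\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_j,
\end{equation}
which holds when $f$ is a function of $z_1,\dots,z_j$. It bounds the drop of
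$\nu$ under differentiation.

{\bf Proof of Proposition 4.} Since $\Sigma$ is mobile and $\nu(\Sigma)>0$,
the centre $B$ has codimension at least two. At a general point of $B$ choose
algebraic local coordinates $z_1,\dots,z_{M-1}$ on $V$ such that $z_1$ and
$z_2$ vanish on $B$. Take $j=M-1$ in (\ref{wedge}). At least one of
$dz_1,dz_2$ remains on the right, so that side has order at least $\nu(f)+1$.
Hence
$$
\nu(\partial f/\partial z_i)\geq\nu(f)-a(\nu).
$$
Let $\mu=\mult_BD$. Some derivative of order $\mu$ of a local equation of $D$
is a unit, so $\mu\,a(\nu)\geq\nu(D)>n\,a(\nu)$. Q.E.D.

\section{The main construction}

It remains to prove Proposition 5 (ii). The centre of $\nu$ is now the origin
$o\in{\mathbb A}^M$. We evaluate $\nu$ on polynomials and differential forms
by restricting them to $V$, with $\nu(0)=\infty$. A homogeneous form in
$x_0,\dots,x_M$ is evaluated by first setting $x_0=1$.

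\subsection{The weights of a maximal singularity}

Put $A_0=0$, and for $1\leq j\leq M-1$ put
$$
A_j=\min\nu(d\ell_1\wedge\dots\wedge d\ell_j),\qquad b_j=A_j-A_{j-1}.
$$
The minimum is taken over all linear forms $\ell_i$ in $x_1,\dots,x_M$. It is
attained on a dense open set of $j$-tuples, because the $j$-forms with constant
coefficients and order greater than $A_j$ make up a proper linear subspace.

By Lemma 2 (ii), $b_1=\min\nu(\ell)\geq1$. By Lemma 2 (i), $b_j\geq b_1$ for
all $j$. By Lemma 2 (iii),
\begin{equation}\label{sum}
b_1+\dots+b_{M-1}=A_{M-1}=a(\nu)+1,
\end{equation}
and $\ell_1,\dots,\ell_{M-1}$ attain $A_{M-1}$ exactly when they are local
coordinates on $V$ at $o$.

Call a system of linear coordinates $x_1,\dots,x_M$ {\it admissible} if
$$
\nu(dx_1\wedge\dots\wedge dx_j)=A_j\quad\text{for all }j\leq M-1,
$$
and the line $\{x_0=x_1=\dots=x_{M-2}=0\}$ misses $\Supp Z$. Admissible systems
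form a dense open subset of $GL_M$. Their lines therefore form a dense open
set of lines in $H_\infty$, which we take as $\mathcal L$.

In admissible coordinates we write $\partial_i=\partial/\partial x_i$, both on
${\mathbb A}^M$ and for the local coordinates $x_1,\dots,x_{M-1}$ on $V$. The
two meanings agree on $\CC[x_1,\dots,x_{M-1}]$.

{\bf Lemma 3.} {\it In admissible coordinates, let $1\leq i\leq j\leq M-1$ and
$f\in\CC[x_1,\dots,x_j]$. Then
$$
\nu(\partial_if)\geq\nu(f)-b_j.
$$
For $j=M-1$ this holds for all $f\in\OO_{o,V}$.}

{\bf Proof.} Identity (\ref{wedge}) and Lemma 2 give
$\nu(\partial_if)+A_j\geq\nu(f)+A_{j-1}$. Q.E.D.

From now on we abbreviate
$$
b=b_{M-1},\qquad\beta=b_{M-2},\qquad s=b_2+\dots+b_{M-2},\qquad
m=\nu(\Sigma).
$$
Since $M\geq4$, the number $\beta$ is one of the summands of $s$. By
(\ref{sum}), $a(\nu)\geq s+b$. Thus
\begin{equation}\label{NF}
\beta\leq s\quad\text{and}\quad m>n(s+b).
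\end{equation}

\subsection{The order function}

The equation of a cone depends on only $M-2$ affine coordinates. So
differentiating it lowers $\nu$ by at most $\beta$, however large $b$ may be.
We modify $\nu$ so that all polynomials behave in this way. For $f\in\CC[x]$
put
$$
w(f)=\min_{\alpha\in{\mathbb Z}_{\geq0}^M}
\bigl(\nu(\partial^\alpha f)+|\alpha|\,\beta\bigr),
$$
where the derivatives are taken on ${\mathbb A}^M$. The span of the derivatives
of a given order does not depend on the linear coordinates, so neither does
$w$.

{\bf Lemma 4.} {\it {\rm (i)} $w$ is an order function with weights
$(b_1,\dots,b_{M-2},\beta,\beta)$.

{\rm (ii)} $w(\partial G/\partial x_i)\geq w(G)-\beta$ for every homogeneous
form $G$ and $0\leq i\leq M$.

{\rm (iii)} $w(R_L)=\nu(R_L)$ for every $L\in\mathcal L$.}

{\bf Proof.} (i) Property (a) follows from the Leibniz rule. Property (b) holds
because $w(x_i)=\min(\nu(x_i),\beta)\geq b_1$. For (c), fix admissible
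coordinates; these are the coordinates in which $\deg_\rho$ is taken.

Given $f\neq0$, put $f_M=f$. For $j=M,\dots,1$, let $\alpha_j$ be the degree of
$f_j$ in $x_j$, and put $f_{j-1}=\partial_j^{\alpha_j}f_j$. Each $f_j$ is a
non-zero element of $\CC[x_1,\dots,x_j]$. In particular $f_0=\partial^\alpha f$
is a non-zero constant, so $x^\alpha$ occurs in $f$ and $\nu(f_0)=0$. Lemma 3
gives $\nu(f_j)\leq\nu(f_{j-1})+\alpha_jb_j$ for $j\leq M-2$. Therefore
$$
w(f)\leq\nu(f_{M-2})+(\alpha_{M-1}+\alpha_M)\beta
\leq\sum_{j\leq M-2}\alpha_jb_j+(\alpha_{M-1}+\alpha_M)\beta\leq\deg_\rho f.
$$

(ii) For $i\geq1$ this is immediate from the definition of $w$. For $i=0$ it
then follows from Euler's formula, which at $x_0=1$ reads
$\partial_0G=(\deg G)\,G-\sum_{i\geq1}x_i\partial_iG$.

(iii) Compute $w$ in admissible coordinates whose line is $L$. There
$R_L\in\CC[x_1,\dots,x_{M-2}]$, so Lemma 3 gives
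$\nu(\partial^\alpha R_L)\geq\nu(R_L)-|\alpha|\beta$ for all $\alpha$. Q.E.D.

\subsection{The estimate for $\nu(R_L)$}

{\bf Lemma 5.} {\it For every $L\in\mathcal L$ we have $\nu(R_L)\geq m^2/b$.}

{\bf Proof.} We bound $\nu(R_L)$ from below by the intersection number of two
plane curves. Take admissible coordinates whose line is $L$. In the local
coordinates $x_1,\dots,x_{M-1}$ on $V$, the map $\pi_L$ forgets $x_{M-1}$. Let
$\OO'=\CC\{x_1,\dots,x_{M-2}\}$ and $\OO=\CC\{x_1,\dots,x_{M-1}\}$ be the rings
of convergent power series. Let $g_1,g_2\in\OO_{o,V}$ be local equations of
$D_1,D_2$, so that $\nu(g_i)\geq m$.

Since $\pi_L$ is finite on $\Supp Z$, one of the $g_i$, say $g_1$, is not
identically zero on the $x_{M-1}$-axis. By Weierstrass division, $\OO/(g_1)$ is
a free $\OO'$-module of finite rank. Let $r\in\OO'$ be the determinant of
multiplication by $g_2$ on this module. Over a discrete valuation ring, the
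order of the determinant of a square matrix is the length of its cokernel.
Applied at the height one primes of $\OO'$, this shows that $\ddiv r$ is the
direct image of the germ of $Z$ at $o$. Any other points of $Z$ over $\pi_L(o)$
add effective divisors to $(\pi_L)_*Z$. Hence $r$ divides $R_L$ in $\OO'$.

Take a smooth curve germ on $V^\sharp$ that meets $E$ transversally at a
general point, and let $\gamma(t)=(\gamma_1(t),\dots,\gamma_{M-1}(t))$ be its
image in $V$. Then $\ord_tf(\gamma(t))\geq\nu(f)$ for every $f\in\OO_{o,V}$.
Since the point is general, equality holds for $f=R_L$. Put
$$
h_i(t,u)=g_i\bigl(\gamma_1(t),\dots,\gamma_{M-2}(t),\gamma_{M-1}(t)+u\bigr)
=\sum_{k\geq0}(\partial_{M-1}^kg_i)(\gamma(t))\,\frac{u^k}{k!}.
$$
Substitute $x_j=\gamma_j(t)$, $j\leq M-2$, in the matrix of multiplication by
$g_2$. The result is a matrix over $\CC\{t\}$ with determinant $r(\gamma(t))$
and cokernel $\CC\{t,u\}/(h_1,h_2)$. Therefore
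$$
\nu(R_L)\geq\ord_tr(\gamma(t))=\dim\CC\{t,u\}/(h_1,h_2).
$$

By Lemma 3, $\nu(\partial_{M-1}^kg_i)\geq m-kb$. So every monomial $t^ju^k$ of
$h_i$ satisfies $j+kb\geq m$. This means that the two curves $h_i(t,v^b)=0$ in
the $(t,v)$-plane have multiplicity at least $m$ at the origin. Their
intersection number there is thus at least $m^2$. It equals
$b\cdot\dim\CC\{t,u\}/(h_1,h_2)$, because $\CC\{t,v\}$ is free of rank $b$ over
$\CC\{t,v^b\}$. Q.E.D.

{\bf Proof of Proposition 5 (ii).} For every $L\in\mathcal L$, Lemma 4 (iii),
Lemma 5 and (\ref{NF}) give
$$
w(R_L)\geq\frac{m^2}{b}>n^2\,\frac{(s+b)^2}{b}\geq4n^2s.
$$
By Lemma 4 (ii), differentiating $n^2$ times lowers $w$ by at most $n^2\beta$.
Since $\beta\leq s$, every $f\in\Lambda$ satisfies
$$
w(f)>n^2(4s-\beta)\geq n^2(s+2\beta).
$$
By Lemma 4 (i), $s+2\beta=\rho_2+\dots+\rho_M$. This proves Proposition 5, and
with it the theorem. Q.E.D.

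\section*{References}
\begingroup\small\setlength{\parindent}{0pt}

[C1] A. Corti, Factoring birational maps of threefolds after Sarkisov,
J. Algebraic Geom. {\bf 4} (1995), 223--254.

[C2] A. Corti, Singularities of linear systems and 3-fold birational geometry,
in: Explicit Birational Geometry of 3-folds, Cambridge University Press, 2000,
259--312.

[Ch] I. A. Cheltsov, On a smooth four-dimensional quintic, Sb. Math. {\bf 191}
(2000), 1399--1419.

[dF] T. de Fernex, Birationally rigid hypersurfaces, Invent. Math. {\bf 192}
(2013), 533--566; Erratum, Invent. Math. {\bf 203} (2016), 675--680,
arXiv:1506.07086.

[dFEM1] T. de Fernex, L. Ein and M. Musta\c t\u a, Bounds for log canonical
thresholds with applications to birational rigidity, Math. Res. Lett. {\bf 10}
(2003), 219--236, arXiv:math/0212211.

[dFEM2] T. de Fernex, L. Ein and M. Musta\c t\u a, Multiplicities and log
canonical threshold, J. Algebraic Geom. {\bf 13} (2004), 603--615,
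arXiv:math/0205171.

[F] W. Fulton, Intersection Theory, Springer, 1984.

[Fa] G. Faltings, Diophantine approximation on abelian varieties, Ann. of Math.
{\bf 133} (1991), 549--576.

[IM] V. A. Iskovskikh and Yu. I. Manin, Three-dimensional quartics and
counterexamples to the L\"uroth problem, Math. USSR Sb. {\bf 15} (1971),
141--166.

[K] J. Koll\'ar, The rigidity theorem of
Fano--Segre--Iskovskikh--Manin--Pukhlikov--Corti--Cheltsov--de
Fernex--Ein--Musta\c t\u a--Zhuang, arXiv:1807.00863.

[P1] A. V. Pukhlikov, Birational isomorphisms of four-dimensional quintics,
Invent. Math. {\bf 87} (1987), 303--329.

[P2] A. V. Pukhlikov, Birational automorphisms of Fano hypersurfaces,
Invent. Math. {\bf 134} (1998), 401--426.

[P3] A. V. Pukhlikov, Birationally rigid Fano hypersurfaces, Izv. Math.
{\bf 66} (2002), 1243--1269, arXiv:math/0201302.

[T] M. Temkin, Metrization of differential pluriforms on Berkovich analytic
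spaces, in: Nonarchimedean and Tropical Geometry, Springer, 2016.

[Z] Z. Zhuang, Birational superrigidity and K-stability of Fano complete
intersections of index one, Duke Math. J. {\bf 169} (2020), 2205--2229,
arXiv:1802.08389.

\endgroup
\end{document}
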